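\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Qb{\overline{\mathbb Q}}
\def\B#1{\mathbf{#1}}
\def\cal#1{\mathcal{#1}}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Rational points on quintic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every rational quintic form in at least $330\,000$ variables has a non-trivial rational zero. No condition on singularities or local solubility is imposed. We also show that $206$ variables suffice over $\Q_p$ for every prime $p\ge5$, and that $123\,716$ suffice for every prime. These results improve on work of Wooley and of Zahid, respectively.
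\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Birch \cite{Bir57}, a rational form of odd degree has a non-trivial rational zero as soon as it has enough variables. For cubic forms we now know how many are enough: Davenport \cite{Dav} showed that $16$ suffice, and Bonolis, Browning, Glas and Wang \cite{BBGW} have recently reached the optimal number $10$. In higher degrees it is a long-standing problem to find a bound of reasonable size. The polynomial bounds of Lampert, Snowden and Ziegler \cite{LSZ} are not explicit, and the bound for a single quintic form in Wooley's paper \cite{W97} is of size roughly $10^{10^{32}}$. Wooley later announced a far more efficient approach based on singular points \cite{W08}, leading to a bound of about $1.7$ million. We quote this figure from memory, and know of no published proof. Our first result is as follows.

\begin{thm}\label{t:Q}
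Let $F\in\Z[x_1,\dots,x_n]$ be a quintic form in $n\ge330\,000$ variables. Then $F$ has a non-trivial rational zero.
\end{thm}

The circle method applies when $F$ is not too singular and has non-singular zeros in every completion of $\Q$. We show that the failure of either hypothesis also produces a rational zero. If non-singular zeros are missing at some place, then $F$ vanishes on a rational linear space of bounded codimension. If $F$ is very singular, then on such a space it is a short sum of products of quadratic and cubic forms, and a recent theorem of Dietmann and Wooley \cite{DW} provides a common zero of the cubic factors. The main difficulty in this second case is to obtain a sum that is both short and defined over $\Q$.\smallskip

The local problem is of interest in its own right. Artin's conjecture predicts that $26$ variables suffice for quintic forms over $\Q_p$. Following Laxton and Lewis \cite{LL}, this was confirmed for $p\ge47$ by Leep and Yeomans \cite{LY}, for $p\ge17$ by Heath-Brown \cite{HB}, and for $p\ge11$ by Dumke \cite{Dum}. Zahid \cite{Zah} showed that $4\,562\,912$ variables suffice for all primes. We reduce this number.

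\begin{thm}\label{t:Qp}
Let $F\in\Q_p[x_1,\dots,x_n]$ be a quintic form. Then $F$ has a non-trivial zero over $\Q_p$ in each of the following cases:
\begin{enumerate}[(a)]
\item $p\ge5$ and $n\ge206$;
\item $p\in\{2,3\}$ and $n\ge123\,716$.
\end{enumerate}
\end{thm}

By Birch's work \cite{Bir62}, non-singular quintic forms in more than $128$ variables satisfy the Hasse principle. We therefore have the following consequence.

\begin{cor}
A non-singular rational quintic form in $n\ge206$ variables has a non-trivial rational zero if and only if it has non-trivial zeros over $\Q_2$ and $\Q_3$. This is always the case when $n\ge123\,716$.
\end{cor}

Part (b) of Theorem~\ref{t:Qp} comes from inserting the results of \cite{DW} into the method of Heath-Brown and Zahid. Part (a) rests on a different idea, namely a structure theorem over finite fields. Here and below, a zero $\B x$ of a polynomial $f$ is called \emph{non-singular} if $\nabla f(\B x)\ne\B 0$.

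\begin{thm}\label{t:Fp}
Let $p\ge5$, and let $f\in\F_p[x_1,\dots,x_n]$ be a quintic form with no non-singular zero in $\F_p^n$. Then $f$ vanishes identically on a subspace of $\F_p^n$ of codimension at most $41$. For $p=2$ no such bound on the codimension exists.
\end{thm}

None of our constants is likely to be sharp. In particular, we do not reach Artin's prediction for $p=5$ and $p=7$, and the least admissible number in Theorem~\ref{t:Q} remains unknown.

\section{The construction of rational zeros}

We begin with a criterion for the existence of rational linear spaces.

\begin{lem}\label{l:lattice}
Let $G_1,\dots,G_r\in\Z[x_1,\dots,x_n]$ be forms of degree $d$, and let $c\ge0$. Suppose that for arbitrarily large integers $M$ there is a lattice $\Lambda\subseteq\Z^n$ of index at most $M^c$ on which all values of the $G_i$ are divisible by $M$. Then the $G_i$ vanish on a common rational subspace of codimension at most $dc$.
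\end{lem}

\begin{proof}
Let $\Psi_i$ be the symmetric $d$-linear form with $\Psi_i(\B x,\dots,\B x)=d!\,G_i(\B x)$. The number $\Psi_i(\B x_1,\dots,\B x_d)$ is an integral linear combination of the values of $G_i$ at sums of the $\B x_j$, so it is divisible by $M$ when all $\B x_j$ lie in $\Lambda$. Choose $\eta>0$, independent of $M$, so that this number is less than $M$ in absolute value whenever all $|\B x_j|\le\eta M^{1/d}$. The vectors of $\Lambda$ of length at most $\eta M^{1/d}$ then span a subspace on which every $G_i$ vanishes.

If this subspace has codimension $h$, then $h$ of the successive minima of $\Lambda$ exceed $\eta M^{1/d}$, and the others are at least $1$. Minkowski's second theorem gives $M^{h/d}\ll M^c$. Since $h$ is an integer, we have $h\le dc$ once $M$ is large.
\end{proof}

As a consequence we recover a descent principle due to Derksen \cite{Der} and to Kazhdan and Polishchuk \cite{KP}.

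\begin{lem}\label{l:descent}
If finitely many rational forms of degree $d$ vanish on a common subspace of $\Qb^n$ of codimension $c$, then they vanish on a common rational subspace of codimension at most $dc$.
\end{lem}

\begin{proof}
We may take the forms to be integral. The subspace is defined over a number field, and this field embeds into $\Q_p$ for some prime $p$. Hence the forms vanish on a subspace $Y\subseteq\Q_p^n$ of codimension $c$. The lattice
\begin{equation}\label{eq:lattice}
\Z^n\cap\bigl((Y\cap\Z_p^n)+p^j\Z_p^n\bigr)
\end{equation}
has index $p^{jc}$, and we apply Lemma~\ref{l:lattice} with $M=p^j$.
\end{proof}

The next lemma supplies the local input. Its proof is given at the end of Section~\ref{s:padic}.

\begin{lem}\label{l:local}
An integral quintic form in $n\ge330\,000$ variables with no non-trivial rational zero has non-singular zeros over $\R$ and over every $\Q_p$.
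\end{lem}

For a rational form $G$ we write $\sing G$ for the affine variety over $\Qb$ defined by $\nabla G=\B 0$. Given a rational quintic form $F$, let $\Phi$ be the symmetric $5$-linear form with $\Phi(\B x,\dots,\B x)=F(\B x)$, and put
\[
\cal M=\{(\B x_1,\dots,\B x_4)\in\Q^{4n}:\Phi(\B x_1,\dots,\B x_4,\B e_j)=0\text{ for }1\le j\le n\},
\]
where the $\B e_j$ are the unit vectors. Let $g(F)$ be the codimension of the Zariski closure of $\cal M$. It is important that only rational points enter this definition. We require two results from the literature.

\begin{thm}\label{t:circle}
Let $F$ be an integral quintic form with non-singular zeros over $\R$ and over every $\Q_p$. Then $F$ has a non-trivial rational zero if either
\begin{enumerate}[(i)]
\item $g(F)\ge129$, or
\item $\codim\sing F\ge101$.
\end{enumerate}
\end{thm}

\begin{proof}
In case (i), the set $\cal M$ contains $O(P^{4n-129})$ integer points of height at most $P$. Birch's argument \cite{Bir62} uses its hypothesis on the singular locus only through such an estimate, and requires the saving in the exponent to exceed $(d-1)2^d=128$. This formulation, in terms of the invariant $g$, is due to Schmidt \cite{Sch}. It gives the Hardy--Littlewood asymptotic formula, whose constant is positive because of the non-singular local zeros. Case (ii) is the case $d=5$ of Diao and Wurzinger \cite[Theorem~1.1]{DiWu}.
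\end{proof}

\begin{thm}[{Dietmann and Wooley \cite[Theorems 1.1 and 1.2]{DW}}]\label{t:DW}
Any $r$ cubic forms over $\Q$ or $\Q_p$ in more than $30r^2$ variables have a common non-trivial zero over that field. Over $\Q_p$ with $p$ odd, more than $26r^2$ variables suffice.
\end{thm}

We now describe the forms to which Theorem~\ref{t:circle} does not apply. We use the Taylor expansion argument of Kazhdan, Lampert and Polishchuk \cite{KLP}, carried out at a rational point of the multilinear variety. For closely related arguments see \cite{CM} and \cite{BL}.

\begin{lem}\label{l:decomp}
Let $F$ be a rational quintic form, and put $g=g(F)$. There is a rational subspace of codimension at most $2g$ on which
\begin{equation}\label{eq:QC}
F=Q_1C_1+\dots+Q_kC_k
\end{equation}
with $k=2g$, where the $Q_i$ are rational quadratic forms and the $C_i$ are rational cubic forms, possibly zero.
\end{lem}

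\begin{proof}
Choose an irreducible component $\cal Y$ of codimension $g$ of the closure of $\cal M$. Rational points are dense in $\cal Y$. Hence $\cal Y$ is defined over $\Q$ and has a smooth rational point $(\B a_1,\dots,\B a_4)$. In the local ring of affine space over $\Q$ at this point, the ideal of $\cal Y$ has $g$ generators $u_1,\dots,u_g$. We may therefore write
\[
\Phi(\B x_1,\dots,\B x_4,\B e_j)=\sum_{i=1}^gu_iv_{ij}\qquad(1\le j\le n)
\]
with $v_{ij}$ in the local ring. Substitute $\B x_l=\B a_l+\B z$ for $1\le l\le4$, multiply by $z_j$, and sum over $j$. This gives an identity
\[
\Phi(\B a_1+\B z,\dots,\B a_4+\B z,\B z)=\sum_{i=1}^gU_i(\B z)V_i(\B z),
\]
in which $U_i,V_i\in\Q[[\B z]]$ have no constant term. Denoting homogeneous parts by superscripts and comparing terms of degree $5$, we obtain
\[
F=\sum_{i=1}^g\bigl(U_i^{(1)}V_i^{(4)}+U_i^{(2)}V_i^{(3)}+U_i^{(3)}V_i^{(2)}+U_i^{(4)}V_i^{(1)}\bigr).
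\]
It remains to restrict to the subspace on which all $U_i^{(1)}$ and $V_i^{(1)}$ vanish.
\end{proof}

A large singular locus allows us to shorten the sum \eqref{eq:QC}. Put
\[
\varphi(k)=3k(k+100).
\]

\begin{lem}\label{l:shorten}
Let $F$ be a quintic form on $\Q^m$ of the shape \eqref{eq:QC}. Suppose that $k\ge51$ and $\codim\sing F\le100$. Then for some $k'$ with $0\le k'<k$ there is a rational subspace of codimension at most $\varphi(k)-\varphi(k')$ on which $F$ has the shape \eqref{eq:QC} with $k'$ terms.
\end{lem}

\begin{proof}
For $\lambda,\mu\in\Qb^k$ write $C_\lambda=\sum\lambda_iC_i$ and $Q_\mu=\sum\mu_iQ_i$. We first claim that there are an integer $E$ with $1\le E\le k$ and a non-zero vector $\nu\in\Qb^E\times\{0\}^{k-E}$ such that one of $C_\nu$ and $Q_\nu$ vanishes on a subspace of $\Qb^m$ of codimension at most $100+2k-E$.

Let $Y$ be an irreducible component of $\sing F$ of dimension at least $m-100$. The gradients of the $2k$ forms $Q_i,C_i$ are linearly dependent at a general point of $Y$. Indeed, if one of these forms does not vanish on $Y$, a relation is given by
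\[
\B 0=\nabla F=\sum_i(C_i\nabla Q_i+Q_i\nabla C_i).
\]
If they all vanish on $Y$, then at a smooth point their gradients lie in the conormal space of $Y$, which has dimension at most $100<2k$. It follows that the variety
\[
\{(\B x,\lambda,\mu):(\lambda,\mu)\ne(0,0),\ \nabla C_\lambda(\B x)+\nabla Q_\mu(\B x)=\B 0\}
\]
has an irreducible component $\cal J$ of dimension at least $m-99$.

Suppose first that $\lambda=0$ throughout $\cal J$. Projecting to $\mu$, we find $\mu\ne0$ for which the radical of $Q_\mu$ has codimension at most $99+k$. The claim then holds with $E=k$.

Otherwise, let $\cal B\subseteq\PP^{k-1}$ be the closure of the image of $\cal J$ under the rational map given by $\lambda$, and put $\delta=\dim\cal B$. The fibre over a general point $[\lambda]\in\cal B$ has dimension at least $m-99-\delta$. On fixing the scaling of $\lambda$ and the $k$ coordinates of $\mu$ suitably, we obtain an affine variety
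\[
\{\B x:\nabla C_\lambda(\B x)+\nabla Q_\mu(\B x)=\B 0\}
\]
of dimension at least $m-100-k-\delta$. Its points at infinity satisfy $\nabla C_\lambda=\B 0$, whence
\[
\codim\sing C_\lambda\le100+k+\delta.
\]
The varieties $\sing C_\lambda$ are cones, so their dimension is upper semicontinuous in $\lambda$. This inequality therefore holds at every point of $\cal B$. Put $E=k-\delta$, and choose a point of $\cal B$ with $\lambda_{E+1}=\dots=\lambda_k=0$. Any cubic form $C$ over $\Qb$ vanishes on a subspace of codimension at most $\codim\sing C$, by \cite[Lemma~2.2]{DW}. This proves the claim.

Suppose that the claim holds for $C_\nu$. The Galois conjugates of $\nu$ span a space defined over $\Q$, whose dimension $D$ satisfies $1\le D\le E$. Choosing $D$ independent conjugates, we see that the forms $C_\lambda$ with $\lambda$ in this space vanish on a common subspace of $\Qb^m$ of codimension at most $D(100+2k-E)$. By Lemma~\ref{l:descent} they vanish on a rational subspace of codimension at most
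\[
3D(100+2k-E)\le3D(100+2k-D)=\varphi(k)-\varphi(k-D).
\]
After an invertible rational linear transformation of the $C_i$, and the contragredient transformation of the $Q_i$, we may assume that $C_1,\dots,C_D$ vanish on this subspace. The lemma follows with $k'=k-D$. If the claim holds for $Q_\nu$, the same argument applies with the two sets of forms interchanged, and the factor $3$ is replaced by $2$.
\end{proof}

We can now prove Theorem~\ref{t:Q}. Suppose that $F$ has no non-trivial rational zero. By Lemma~\ref{l:local} and Theorem~\ref{t:circle} we have $g(F)\le128$ and $\codim\sing F\le100$. Since $\sing F$ is a cone, the second inequality persists on restriction to any subspace. By Lemma~\ref{l:decomp}, adding zero terms if necessary, we obtain \eqref{eq:QC} with $k=256$ on a rational subspace of codimension at most $256$.

Apply Lemma~\ref{l:shorten} repeatedly until $k\le50$. We then have \eqref{eq:QC} on a rational subspace $W$ with
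\[
\dim W\ge n-256-\varphi(256)+\varphi(k)=n-273\,664+\varphi(k).
\]
For $0\le k\le50$ one has $30k^2-\varphi(k)=27k^2-300k\le52\,500$. As $n>326\,164$, it follows that $\dim W>30k^2$. By Theorem~\ref{t:DW}, or trivially if $k=0$, there is a non-zero vector of $W$ at which $C_1,\dots,C_k$ all vanish. This is a zero of $F$, and the contradiction completes the proof.

\section{The construction of $p$-adic zeros}\label{s:padic}

For a quintic form $F$ over a field $K$ we write
\[
F(s\B x+t\B y)=\sum_{j=0}^5s^{5-j}t^jF_j(\B x,\B y).
\]
Thus $F_j$ has bidegree $(5-j,j)$, and $F_j(\B x,\B y)=F_{5-j}(\B y,\B x)$. Suppose that $F$ has no non-singular zero over $K$. By the chain rule, the same is true after any affine linear substitution. If $\B x$ and $\B y$ are zeros of $F$ over $K$, we therefore have
\begin{equation}\label{eq:secant}
F(s\B x+t\B y)=s^2t^2\bigl(sF_2(\B x,\B y)+tF_3(\B x,\B y)\bigr),\qquad F_2(\B x,\B y)F_3(\B x,\B y)=0.
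\end{equation}
The first identity holds because both zeros are singular, and the second because the binary form would otherwise have a simple root. This observation is familiar from earlier work on quintic forms (see \cite{LY} and \cite{HB}).

We first treat the primes $p\ge5$, using Theorem~\ref{t:Fp}. The proof of that theorem in Section~\ref{s:finite} uses nothing from the present section except \eqref{eq:secant}.

\begin{lem}\label{l:chain}
Let $p\ge5$, and let $F\in\Z_p[x_1,\dots,x_n]$ be a quintic form with no non-singular zero over $\Q_p$. For every $j\ge0$ there is a lattice $L_j\subseteq\Z_p^n$ of index at most $p^{41j}$ such that $p^{-j}F$ has integral coefficients with respect to a basis of $L_j$.
\end{lem}

\begin{proof}
Take $L_0=\Z_p^n$. Given $L_j$, Hensel's lemma shows that the reduction of $p^{-j}F$ has no non-singular zero in $L_j/pL_j$. By Theorem~\ref{t:Fp} it vanishes identically on a subspace of codimension at most $41$. Let $L_{j+1}$ be the preimage of this subspace in $L_j$.
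\end{proof}

To deduce Theorem~\ref{t:Qp}(a), suppose that $F$ has integral coefficients and no non-trivial zero. By compactness we have $|F(\B x)|_p\gg|\B x|_p^5$. Every $\B x\in L_j$ thus satisfies $|\B x|_p\ll p^{-j/5}$, so the index of $L_j$ is $\gg p^{jn/5}$. On letting $j\to\infty$ we find that $n\le205$, as required.

For the primes $2$ and $3$ we follow the method of \cite{HB} and \cite{Zah}.

\begin{lem}\label{l:mixed}
Let $D=6750$ if $p=2$, and $D=5850$ if $p=3$. A system of $a$ linear, $b$ quadratic and $15$ cubic forms over $\Q_p$ in $n$ variables has a non-trivial zero if
\[
n>a+2b(b+1)+(b+1)D.
\]
\end{lem}

\begin{proof}
By Leep \cite{Leep}, any $b$ quadratic forms over $\Q_p$ in more than $2b(b+1)$ variables have a common non-trivial zero. Suppose that the linear and quadratic forms vanish on a subspace $U$ of dimension $j\le D$. To enlarge $U$, we seek a vector in a complement of $U$ satisfying $a+bj$ linear and $b$ quadratic equations. Leep's theorem provides one. We thus reach dimension $D+1$, and Theorem~\ref{t:DW} with $r=15$ applies on the resulting space.
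\end{proof}

Let $v$ be the $p$-adic valuation. We call $\B z$ \emph{polar to} $\B x$ if $F_j(\B x,\B z)=0$ for $j=1,2,3$. These conditions are linear, quadratic and cubic in $\B z$, respectively.

\begin{lem}\label{l:polar}
Let $p\in\{2,3\}$, and suppose that $F$ has no non-trivial zero over $\Q_p$. If $\B z$ is polar to $\B x$ and $v(F(\B x))=v(F(\B z))=\ell$ with $\ell\in\Z$, then $v(F_4(\B x,\B z))=\ell$.
\end{lem}

\begin{proof}
We have $p^{-\ell}F(s\B x+\B z)=as^5+es+c$, where $a$ and $c$ are units. If $v(e)>0$, this polynomial has a simple root modulo $p$, since $s\mapsto s^5$ permutes $\F_p^\times$. If $v(e)<0$, then after division by $e$ it reduces to $s$. In both cases Hensel's lemma gives a simple root in $\Q_p$. This yields a non-singular, and hence non-trivial, zero of $F$.
\end{proof}

We now prove Theorem~\ref{t:Qp}(b). Suppose that $F$ has no non-trivial zero. We construct ordered sets $S_0,\dots,S_4$, initially empty, such that $v(F(\B x))=\ell$ for all $\B x\in S_\ell$. As long as each set has at most two elements, we choose a vector $\B z\ne\B 0$ satisfying the following conditions for every $\ell$.
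\begin{enumerate}[(i)]
\item If $p=2$, then $\B z$ is polar to the sum of each non-empty subset of $S_\ell$. This requires at most $3$ linear, $3$ quadratic and $3$ cubic equations.
\item If $p=3$, then $\B z$ is polar to every vector in the span of $S_\ell$. This requires at most $5$ linear, $4$ quadratic and $3$ cubic equations.
\end{enumerate}
By Lemma~\ref{l:mixed} such a vector exists if $n>108\,495$ in the first case, and if $n>123\,715$ in the second. Rescale $\B z$ so that $\ell=v(F(\B z))$ lies in $\{0,\dots,4\}$, and append it to $S_\ell$. After at most eleven steps, some $S_\ell$ consists of three vectors $\B x,\B y,\B z$, in this order.

Let $p=2$. By Lemma~\ref{l:polar}, the three terms in
\[
F(\B x+\B y)=F(\B x)+F_4(\B x,\B y)+F(\B y)
\]
have valuation $\ell$, and hence so has their sum. The same lemma now shows that $F_4(\B x,\B z)$, $F_4(\B y,\B z)$ and $F_4(\B x+\B y,\B z)$ all have valuation $\ell$. This is impossible in $\Q_2$, since the third of these numbers is the sum of the other two.

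Let $p=3$. By Lemma~\ref{l:polar}, the form $3^{-\ell}F(s\B x+t\B y+u\B z)$ is integral. After changing the signs of the variables if necessary, its reduction is
\[
s^5+\alpha st^4+t^5+(\beta s+\gamma t)u^4+u^5\qquad(\alpha,\beta,\gamma\in\{\pm1\}).
\]
This form always has a non-singular zero over $\F_3$, as the following table shows.
\[
\begin{array}{c|c|c}
\text{case}&\text{zero }(s,t,u)&\text{non-zero derivative}\\\hline
\beta=1&(1,0,1)&\partial/\partial t\\
\beta=-1,\ \alpha=1&(1,-1,\gamma)&\partial/\partial s\\
\alpha=\beta=-1,\ \gamma=1&(0,1,1)&\partial/\partial s\\
\alpha=\beta=\gamma=-1&(1,-1,1)&\partial/\partial t
\end{array}
\]
Hensel's lemma yields a non-singular zero of $F$, a contradiction. This completes the proof of Theorem~\ref{t:Qp}.

The circle method requires non-singular local zeros. The next lemma shows what happens when zeros are plentiful but all singular.

\begin{lem}\label{l:linear}
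Let $K$ be a field of characteristic zero over which every quintic form in more than $N$ variables has a non-trivial zero. If a quintic form $F\in K[x_1,\dots,x_n]$ has no non-singular zero over $K$, then $F$ and $\nabla F$ vanish on a subspace of $K^n$ of codimension at most $N$.
\end{lem}

\begin{proof}
Let $Z\subseteq K^n$ be the set of zeros of $F$. Its Zariski closure $\overline Z$ is a cone. This cone has codimension at most $N$, since otherwise a general subspace of $K^n$ of dimension $N+1$ would meet it only at the origin. Let $Y$ be an irreducible component of $\overline Z$, over $\overline K$, of maximal dimension. Then $Y$ is a cone in which $Y\cap Z$ is dense.

By \eqref{eq:secant}, the product $F_2F_3$ vanishes on the irreducible variety $Y\times Y$. Hence one factor vanishes there, and since $F_2(\B x,\B y)=F_3(\B y,\B x)$, both do. It follows from \eqref{eq:secant} that $\B x+\B y\in Z$ for all $\B x,\B y\in Y\cap Z$. The closure of $Y+Y$ is therefore an irreducible subvariety of $\overline Z$ containing $Y$, and so equals $Y$. Thus $Y$ is a linear space. By the density of $Y\cap Z$ it is defined over $K$, and both $F$ and $\nabla F$ vanish on it.
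\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:local}]
Suppose that $F$ has no non-singular zero over some completion of $\Q$. We show that $F$ vanishes on a non-zero rational subspace.

Over $\R$ we apply Lemma~\ref{l:linear} with $N=1$. It shows that $F$ has a linear factor, and so vanishes on a hyperplane defined over $\Qb$. Lemma~\ref{l:descent} gives a rational subspace of codimension at most $5$ on which $F$ vanishes.

Over $\Q_p$ with $p\ge5$, we apply Lemma~\ref{l:lattice} to the lattices $L_j\cap\Z^n$ from Lemma~\ref{l:chain}. This gives codimension at most $205$.

Finally, let $p\in\{2,3\}$ and $N=123\,715$. By Theorem~\ref{t:Qp}(b) and Lemma~\ref{l:linear}, both $F$ and $\nabla F$ vanish on a subspace $Y\subseteq\Q_p^n$ of codimension at most $N$. The lattice \eqref{eq:lattice} has index at most $p^{jN}$, and the values of $F$ on it are divisible by $p^{2j}$. Lemma~\ref{l:lattice} now gives codimension at most $5N/2<330\,000$.
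\end{proof}

\section{Quintic forms without non-singular zeros}\label{s:finite}

It remains to prove Theorem~\ref{t:Fp}. Until the final paragraph we work over $\F_p$ with $p\ge5$. The idea is that any two linear spaces of zeros can be joined into one, at the cost of a bounded number of dimensions.

Note that a form of degree $d\le p$ which vanishes at every point of $\F_p^n$ is zero. Indeed, evaluation at the unit vectors shows that no $x_i^d$ occurs, so the form has degree less than $p$ in each variable. The following lemma is standard.

\begin{lem}\label{l:cone}
Let $g$ be a quadratic or cubic form with no non-singular zero. Then its set of zeros $N(g)$ is a subspace of codimension at most $\deg g$, and $g(\B x+\B y)=g(\B y)$ for all $\B x\in N(g)$ and all $\B y$.
\end{lem}

\begin{proof}
If $\B x\in N(g)$, then $\nabla g(\B x)=\B 0$, so $g(s\B x+\B y)$ has degree at most one in $s$. Having no simple root, it is constant. In particular $N(g)$ is a subspace. The bound on its codimension follows from Chevalley's theorem, applied on a complement.
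\end{proof}

\begin{lem}\label{l:bihom}
Let $A$ and $B$ be finite-dimensional vector spaces, and let $G$ be a form of bidegree $(3,2)$ on $A\times B$. Suppose that none of the forms $G(\,\cdot\,,\B b)$ and $G(\B a,\,\cdot\,)$ has a non-singular zero. Then $G$ vanishes on $A'\times B$ for some subspace $A'\subseteq A$ of codimension at most $6$.
\end{lem}

\begin{proof}
Let $e\le3$ be the largest codimension of the spaces $N(G(\,\cdot\,,\B b))$ with $\B b\in B$. If $e=0$ there is nothing to prove. Otherwise, suppose that the maximum is attained at $\B b_0$, and put $A_0=N(G(\,\cdot\,,\B b_0))$. We claim that the corresponding maximum for the restriction of $G$ to $A_0\times B$ is smaller than $e$. The lemma follows by iteration, since $3+2+1=6$.

If the claim fails, there are a vector $\B b\in B$ and a subspace $E\subseteq A_0$ of dimension $e$ such that $g=G(\,\cdot\,,\B b)|_E$ has no non-trivial zero. For $s\in\F_p$ put $G_s=G(\,\cdot\,,\B b+s\B b_0)$. When $\B a\in A_0$, the vector $\B b_0$ is a zero of $G(\B a,\,\cdot\,)$, so Lemma~\ref{l:cone} shows that $G_s|_E=g$. Since $N(G_s)$ has codimension at most $e$, it follows that $A=E\oplus N(G_s)$.

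Fix $\B y\in A$ with $G(\B y,\B b_0)\ne0$, and define $\B m_s\in E$ by $\B y-\B m_s\in N(G_s)$. By Lemma~\ref{l:cone} we have
\begin{equation}\label{eq:shift}
G(\B z+\B y,\B b+s\B b_0)=g(\B z+\B m_s)\qquad(\B z\in E,\ s\in\F_p).
\end{equation}
The left side is a quadratic polynomial in $s$. Its leading coefficient is
\[
G(\B z+\B y,\B b_0)=G(\B y,\B b_0),
\]
which does not depend on $\B z$. Let $\tau$ be the symmetric trilinear form with $\tau(\B z,\B z,\B z)=g(\B z)$. Comparing terms of degree two and one in $\B z$ in \eqref{eq:shift}, we see that
\[
\tau(\B z,\B z,\B m_s)\quad\text{and}\quad\tau(\B z,\B m_s,\B m_s)
\]
are affine linear functions of $s$ for each $\B z\in E$.

The linear map $\B m\mapsto\tau(\,\cdot\,,\,\cdot\,,\B m)$ is injective, because $g$ has no non-trivial zero. The first function therefore shows that $\B m_s=\B m_0+s\B m'$ for some $\B m'\in E$. The second then gives $\tau(\B z,\B m',\B m')=0$ for all $\B z\in E$. Thus $g(\B m')=0$, and so $\B m'=\B 0$. The right side of \eqref{eq:shift} is now independent of $s$, contrary to $G(\B y,\B b_0)\ne0$.
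\end{proof}

\begin{lem}\label{l:join}
Let $f$ be a quintic form with no non-singular zero, and suppose that $f$ vanishes on the subspaces $W$ and $U$. Then $f(\B w+\B u)$ is a form of bidegree $(3,2)$ or $(2,3)$ on $W\times U$.
\end{lem}

\begin{proof}
By \eqref{eq:secant}, the polynomials $f_0$, $f_1$, $f_4$, $f_5$ and $f_2f_3$ vanish at every point of $W\times U$. Each is homogeneous of degree at most $5\le p$ in each of its two arguments, so each vanishes identically on $W\times U$. Hence one of $f_2$ and $f_3$ also vanishes identically there.
\end{proof}

We are now ready to prove Theorem~\ref{t:Fp}. Let $W$ be a subspace of maximal dimension on which $f$ vanishes, and let $S$ be a complement of $W$. Suppose that $\dim S\ge42$.

We first construct a subspace $U\subseteq S$ of dimension $7$ on which $f$ vanishes. Assume that $f$ vanishes on a subspace $U_j\subseteq S$ with basis $\B u_1,\dots,\B u_j$, where $0\le j\le6$. The degrees in $\B y$ of the equations
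\[
f(\B y)=0,\qquad f_2(\B u_i,\B y)=f_3(\B u_i,\B y)=0\quad(1\le i\le j)
\]
have sum $5+5j\le35$. A complement of $U_j$ in $S$ has dimension at least $36$, so by Chevalley's theorem it contains a solution $\B y\ne\B 0$. By Lemma~\ref{l:join}, the function $\B u\mapsto f(\B u+\B y)$ is a quadratic or cubic form on $U_j$. It has no non-singular zero, and by \eqref{eq:secant} it vanishes at each $\B u_i$. Lemma~\ref{l:cone} shows that it vanishes on all of $U_j$. Hence $f$ vanishes on the span of $U_j$ and $\B y$, and we obtain $U$ by induction.

Now apply Lemmas~\ref{l:join} and~\ref{l:bihom} to $f(\B w+\B u)$ on $W\times U$. We find that $f$ vanishes on $W'\oplus U$ or on $W\oplus U'$, where $W'\subseteq W$ or $U'\subseteq U$ has codimension at most $6$. In either case the resulting space has dimension at least $\dim W+1$. This contradicts the choice of $W$, and so $\codim W\le41$.

Finally, let $p=2$, and consider the form
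\[
f=(x_1y_1+\dots+x_my_m)(x_1^2y_1+\dots+x_m^2y_m).
\]
The two factors take the same value at every point of $\F_2^{2m}$. Every zero of $f$ is thus a zero of both factors, and is therefore singular. Moreover, any subspace on which $f$ vanishes is totally isotropic for the first factor, and so has codimension at least $m$. Since $m$ is arbitrary, this completes the proof of Theorem~\ref{t:Fp}.

\end{document}
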